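\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bX}{\mathbb X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Convex minimax regularization for every norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deswarte and Lecu\'e designed a non-convex regularization function that attains the minimax rate over $\ell_1^d$-balls of unknown, but not too small, radius. We construct a \emph{convex} regularization function for \emph{every} norm on $\R^d$, with no restriction on the radius and no logarithmic loss. It also works for norms whose balls make least squares suboptimal. With an arbitrary fixed design, the estimator is minimax up to an absolute constant. With a Gaussian design, the same holds up to a constant factor in the sample size, and this factor disappears under a condition that covers the regimes previously treated for $\ell_1^d$. The proof rests on two results: model selection among subspaces can always be performed by a single norm, obtained by optimal transport; and the local entropy of a symmetric convex body controls its global entropy modulo a subspace.
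\end{abstract}

\textbf{Keywords:} Regularization, minimax rates, model selection, local entropy, optimal transport.

\section{Introduction}

Let $(X_i,Y_i)_{i=1}^N$ be independent observations from the linear model
\begin{equation}\label{eq:model}
Y_i=\inr{X_i,t^*}+\xi_i,
\end{equation}
where the $X_i$ are standard Gaussian vectors in $\R^d$ and the $\xi_i$ are independent of them, centered Gaussian with variance $\sigma^2>0$. In matrix form, $Y=\bX t^*+\xi$. Predicting a new output amounts to estimating $t^*$ in the Euclidean norm $|\cdot|$. Suppose that $t^*$ is believed to be small in some norm $\norm{\cdot}$, with unit ball $K$. The usual procedure is then a regularized empirical risk minimizer (RERM), that is, a minimizer $\hat t$ of
\begin{equation}\label{eq:rerm}
t\mapsto \frac1N|Y-\bX t|^2+\Psi(t).
\end{equation}
Our question is how $\Psi$ should be derived from $\norm{\cdot}$.

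Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, $B$ is the Euclidean unit ball, and $P_E$ is the orthogonal projection onto $E$. The vector $G$ is standard Gaussian with law $\gamma$, and $\ell^*(T)=\E\sup_{t\in T}\inr{G,t}$. The least number of Euclidean balls of radius $r$ that cover $T$ is $\cN(T,r)$.

\subsection{Regularization and model selection}

As in \cite{DL}, we ask the RERM to perform as if $\norm{t^*}$ were known.

\begin{Definition}\label{def}
The minimax rate $\cR_N(\rho)$ is the infimum of the $\zeta$ for which some estimator, allowed to know $\rho$ and $\sigma$, has squared error at most $\zeta$ with probability at least $3/4$ for every $t^*\in\rho K$. A function $\Psi:\R^d\to\R$ is a \textbf{minimax regularization function over $T$} if, for every $t^*\in T$, the RERM satisfies $|\hat t-t^*|^2\le C\cR_N(\norm{t^*})$ with probability at least $3/4$.
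\end{Definition}

The main result of Deswarte and Lecu\'e \cite[Theorem 1.4]{DL} concerns the $\ell_1^d$ norm. When $N$ is not comparable to $d$, they exhibit a non-convex function of $\norm{t}_1$ that is minimax over the complement of an $\ell_1^d$-ball of radius of order $\sigma\sqrt{\log(ed)/N}$. Their proof uses the optimality of least squares over $\ell_1^d$-balls, and they expect minimax regularization to be impossible at constant confidence when this optimality fails. It fails for many bodies, including $\ell_p^d$-balls with $1<p<2$ \cite{Zhang,Cha,AJPU}.

For general norms, the bounds of Lecu\'e and Mendelson \cite{LM13,LM17} involve Gaussian mean widths, which may exceed the minimax rate. That rate is governed by local entropy \cite{YB,Men,Ney23}, and for general bodies it is attained by procedures that search through nets of a known set \cite{Men,Ney23,PZ}. For norms invariant under permutations and sign changes, Neykov \cite{Ney26a} obtains the rate up to a logarithmic factor, in polynomial time, by a sparsity penalty; see \cite{Ney26b} for width-based bounds in high dimension. Optimal convex penalties are known for special structures, the main example being SLOPE for sparse vectors \cite{BLT}. The best convex regularizer for a given model or distribution is studied under other criteria in \cite{TGV,LOSC}, and \cite{CM} shows that convex penalties can miss the exact Bayes risk. We know of no earlier result giving a rate-optimal convex penalty for an arbitrary norm, even with a known radius.

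\subsection{General approach}

A convex penalty $\Phi$ performs well near a point $s$ when its subdifferential $\partial\Phi(s)$ is close to a typical Gaussian vector \cite{CRPW,ALMT,OH}. The quantity $\E\dist^2(G,\partial\Phi(s))$ is usually computed for a given $\Phi$. We prescribe it instead, and show that a suitable $\Phi$ exists.

\begin{Theorem}\label{thm:select}
Let $(E_m)$ be a finite family of linear subspaces of $\R^d$, and let $x_m\ge0$ satisfy $\sum_m e^{-x_m}\le1$. There is a seminorm $\Phi\le\sqrt{3d+3}\,|\cdot|$ such that, for every $m$ and every $s\in E_m$,
\[
\E\dist^2(G,\partial\Phi(s))\le 3\dim E_m+4x_m+3 .
\]
\end{Theorem}

The right-hand side has the order of the model selection penalty of Birg\'e and Massart \cite{BM}. No assumption is made on the relative position of the subspaces.

To apply this to $K$, we need subspaces. For an integer $k\ge0$, define the \emph{local entropy number}
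\[
\eps_k=\eps_k(K)=\sup\Big\{\eps>0:\ K\cap\eps B\text{ has more than }e^k\text{ points at mutual distances}\ge\frac\eps2\Big\},
\]
with $\sup\emptyset=0$. For real $m$, put $\eps_m=\eps_{\lfloor m\rfloor}$.

\begin{Theorem}\label{thm:structure}
Let $K\subset\R^d$ be a symmetric convex body and let $k\ge1$ satisfy $\eps_k>0$. There are a subspace $E$ and a finite set $\Lambda$ such that
\[
\dim E\le Ck,\qquad \log\#\Lambda\le Ck,\qquad K\subset\Lambda+E+C\eps_kB .
\]
\end{Theorem}

Without $E$, the bound on $\log\#\Lambda$ would have to include a factor logarithmic in $\eps_0/\eps_k$, as a $k$-dimensional ball shows. The theorem says that subspaces are the only source of this factor.

\subsection{Overview of the paper and main results}

We measure the complexity of $\rho K$ by
\[
r_N^2(\rho,m)=\min_{0\le k\le m}\Big(\rho^2\eps_k^2+\frac{\sigma^2k}{N}\Big).
\]

\begin{Theorem}\label{thm:main}
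There are absolute constants $c_0,c,C,N_0>0$ with the following property. For every norm $\norm{\cdot}$ on $\R^d$ there is a norm $\Phi$, depending only on $\norm{\cdot}$, such that the statements below hold for all $N\ge N_0$, $\sigma>0$ and $t^*\in\R^d$. Define the convex function
\[
\Psi=\frac{10\sigma}{\sqrt N}\Phi+\Theta,\qquad
\Theta(t)=\mathbf 1_{\{d\le 2N\}}\min_{u\in\R^d}\big(\eps_{c_0N}^2\norm{u}^2+|t-u|^2\big).
\]
Let $\hat t$ be any minimizer of \eqref{eq:rerm}, or any minimizer of the following criterion, which does not use $\sigma$:
\begin{equation}\label{eq:sqrt}
t\mapsto |Y-\bX t|+10\,\Phi(t).
\end{equation}
Write $\rho=\norm{t^*}$.
\begin{enumerate}
\item With probability at least $3/4$, $|\hat t-t^*|^2\le Cr_N^2(\rho,c_0N)$. Moreover, for $1\le k,x\le c_0N$, with probability at least $1-e^{-x}-Ce^{-cN}$,
\[
|\hat t-t^*|^2\le C\Big(\rho^2\eps_k^2+\frac{\sigma^2(k+x)}N\Big).
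\]
\item For every $n\ge1$, $\cR_n(\rho)\ge c\,r_n^2(\rho,20n)$.
\item With probability at least $3/4$, $|\hat t-t^*|^2\le C\cR_{\lfloor c_0N/20\rfloor}(\rho)$. With the same probability, $|\hat t-t^*|^2\le CA^2\cR_N(\rho)$ for any $A\ge1$ such that
\begin{equation}\label{eq:reg}
\rho\,\eps_{c_0N}\le A(\sigma+\rho\,\eps_{20N}).
\end{equation}
\end{enumerate}
\end{Theorem}

Thus, for every norm and every $t^*$, one convex program does as well, up to a constant, as the best estimator that knows $\norm{t^*}$ and $\sigma$ and receives a fixed fraction of the sample. It is minimax at the same sample size unless two things happen together: the noise is negligible, and $\eps_k$ collapses between $k=c_0N$ and $k=20N$. The criterion \eqref{eq:sqrt} follows the square-root Lasso \cite{BCW}. For fixed designs no condition such as \eqref{eq:reg} is needed (Theorem \ref{thm:fixed}).

\begin{Corollary}\label{cor}
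For the $\ell_1^d$ norm and $N\ge N_0$, the convex function $\Psi$ is a minimax regularization function over all of $\R^d$ when $N\le cd$ or $N\ge Cd$. In the remaining range, it is minimax over $\{t:\norm{t}_1\le\sigma\sqrt d\}$.
\end{Corollary}

No ball around the origin is excluded. This does not conflict with \cite[Proposition 1.6]{DL}. That statement concerns estimators that locate each point $\pm\rho e_j$ within $\rho/4$, at a radius where the minimax rate has order $\rho^2$. It therefore rules out only small values of the constant in Definition \ref{def}.

In \cite{DL} the penalty must be a function of $\norm{t}$, whereas ours is not. For general norms this change is necessary.

\begin{Proposition}\label{prop:necessary}
For all large $d$ and all $N\ge d$, there are a norm, a noise level and a vector $t^*$ with $\norm{t^*}=1$ for which the following holds. The estimators of Theorem \ref{thm:main} have squared error at most $C/\sqrt d$ with probability at least $3/4$. On the other hand, with probability at least $3/4$, for every $\psi:\R_+\to\R$, every RERM with penalty $\psi(\norm{t})$ has squared error at least $1/4$.
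\end{Proposition}

\begin{Remark}
Theorem \ref{thm:main} is an existence result: we do not claim that $\Phi$ can be evaluated efficiently. We also do not know whether, with a random design, the constant factor in the sample size can be removed when \eqref{eq:reg} fails.
\end{Remark}

Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor}, using Theorems \ref{thm:select} and \ref{thm:structure}. Those two theorems, the lower bound and Proposition \ref{prop:necessary} are proved in Section \ref{sec:tech}. Section \ref{sec:fixed} treats fixed designs.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first build $\Phi$. We then define an event on which the design and the noise are well behaved, and argue deterministically on that event.

\subsection{Construction of the regularization norm}

The sequence $(\eps_k)$ is non-increasing and $\eps_0=4\max_{t\in K}|t|$. By shrinking towards the origin, the separated set in its definition exists for every $\eps<\eps_k$. Volume comparison shows that $\eps_k=0$ for $k\ge2d$, and that $\eps_k=0$ implies $d\le2k$. Finally,
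\begin{equation}\label{eq:cover}
\cN(K\cap2^jrB,r)\le e^{jk}\qquad\text{for all } r>\eps_k,\ j\ge0 .
\end{equation}
Indeed, for $x\in K$ the map $y\mapsto(y-x)/2$ sends an $r$-separated subset of $K\cap(x+2rB)$ to an $r/2$-separated subset of $K\cap rB$. Hence $K\cap(x+2rB)$ has an $r$-net in $K$ with at most $e^k$ points. Applying this at the radii $2^{j-1}r,\dots,r$ gives \eqref{eq:cover}.

\begin{Proposition}\label{prop:norm}
There is a norm $\Phi\le C\sqrt d\,|\cdot|$ such that:
\begin{itemize}
\item[(i)] $\E\dist^2(G,\partial\Phi(0))\le7$, and $G\in\partial\Phi(0)$ with probability at least $0.9$;
\item[(ii)] for every $t\in\R^d$ and $k\ge1$, some $s$ satisfies
\[
|t-s|\le C\norm{t}\eps_k\qquad\text{and}\qquad\E\dist^2(G,\partial\Phi(s))\le Ck .
\]
\end{itemize}
\end{Proposition}

\begin{proof}
For each of the finitely many $k\ge1$ with $\eps_k>0$, take $E_k$ and $\Lambda_k$ from Theorem \ref{thm:structure}. Give each subspace $E_k+\R\lambda$, $\lambda\in\Lambda_k$, the weight $\log\#\Lambda_k+k+1$, and give $\{0\}$ the weight $1$. Let $\Phi_0$ be the seminorm that Theorem \ref{thm:select} provides for this family, and put $\Phi=\Phi_0+9|\cdot|$.

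Since $\partial\Phi(0)=\partial\Phi_0(0)+9B$, (i) follows from Markov's inequality. If $\eps_k>0$, then $t$ lies within $C\norm{t}\eps_k$ of one of the spaces $E_k+\R\lambda$. Passing from $\Phi_0$ to $\Phi$ increases distances to subdifferentials by at most $9$, so (ii) follows. If $\eps_k=0$, take $s=t$, and use $d\le2k$ together with $\partial\Phi(t)\subset C\sqrt d\,B$.
\end{proof}

\subsection{Probabilistic control of the processes}

Fix $t^*$ and a deterministic point $s$ with $D^2:=\E\dist^2(G,\partial\Phi(s))\le N/64$. Write
\[
b=t^*-s,\quad \tau^2=\sigma^2+|b|^2,\quad W=Y-\bX s=\bX b+\xi,\quad \Delta(h)=\Phi(s+h)-\Phi(s),
\]
and let $\Delta_+$ be the positive part of $\Delta$. The subgradient inequality gives, for all $v$ and $h$,
\begin{equation}\label{eq:subgrad}
\inr{v,h}\le\Delta(h)+\dist(v,\partial\Phi(s))\,|h| .
\end{equation}

\subsubsection{The quadratic process}

Gordon's theorem \cite{Gor} states that, for a subset $T$ of the unit sphere and $y>0$, one has $\inf_{u\in T}|\bX u|\ge\sqrt{N-1}-\ell^*(T)-y$ with probability at least $1-e^{-y^2/2}$. In particular,
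\begin{equation}\label{eq:gordon}
\ell^*(T)\le\frac{\sqrt N}4\ \Longrightarrow\ \inf_{u\in T}|\bX u|\ge\frac{\sqrt N}8\ \text{ with probability at least }1-e^{-N/32}.
\end{equation}

\begin{Lemma}\label{lem:event}
If $c_0$ is small enough, then on an event $\Omega_0$ of probability at least $1-Ce^{-cN}$:
\begin{itemize}
\item[(a)] $|\xi|\le2\sigma\sqrt N$, $|\bX b|\le2\sqrt N|b|$ and $\tau\sqrt N/2\le|W|\le2\tau\sqrt N$;
\item[(b)] $\sqrt N|h|\le8|\bX h|+8\Delta_+(h)$ for all $h$;
\item[(c)] if $d>2N$, some $w$ satisfies $\bX w=W$ and $\Phi(w)\le C|W|$;
\item[(d)] if $d\le2N$, then $N|h|^2\le C(|\bX h|^2+N\Theta(h))$ for all $h$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (a) is concentration of the norm of a Gaussian vector.

For (b), let $T=\{h/|h|:h\ne0,\ \Delta(h)\le\sqrt N|h|/8\}$. By \eqref{eq:subgrad}, $\ell^*(T)\le\sqrt N/8+D\le\sqrt N/4$. So \eqref{eq:gordon} gives (b) when $\Delta(h)\le\sqrt N|h|/8$, and (b) is trivial otherwise.

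For (c), the smallest singular value of $\bX^\top$ is at least $\sqrt d/8$ with probability at least $1-e^{-cd}$. The least-norm solution of $\bX w=W$ then has $|w|\le8|W|/\sqrt d$, and we use $\Phi\le C\sqrt d\,|\cdot|$. This is an analogue of the quotient property of compressed sensing \cite{Woj}.

For (d), let $k=\lfloor c_0N\rfloor$, $r=32\eps_k$ and $T=\{u:|u|=1,\ r\norm{u}\le1\}$. If $r=0$, then $d\le2k$ and $\ell^*(T)\le\sqrt{2k}\le\sqrt N/4$. If $r>0$, then $T\subset r^{-1}(K\cap rB)$. By \eqref{eq:cover}, this set is covered by $e^{4k}$ balls of radius $1/16$, with centers in $2B$. Hence
\[
\ell^*(T)\le2\sqrt{8k}+\sqrt d/16\le\sqrt N/4 .
\]
In both cases \eqref{eq:gordon} yields $\sqrt N|u|\le8|\bX u|+r\sqrt N\norm{u}$ for all $u$. The operator norm of $\bX$ is at most $4\sqrt N$ with probability at least $1-e^{-N/2}$. Therefore, for all $h$ and $u$,
\[
\sqrt N|h|\le8|\bX h|+33\sqrt N|h-u|+32\sqrt N\eps_k\norm{u}.
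\]
Squaring and minimizing over $u$ proves (d).
\end{proof}

\subsubsection{The multiplier process}

The vector $g=\bX^\top\xi/|\xi|$ is standard Gaussian. Let
\[
\delta=\max\big(\dist(0,\partial\Phi(s)),\ \dist(g,\partial\Phi(s))\big).
\]
The distance to a convex set is convex and $1$-Lipschitz. By Jensen's inequality and Gaussian concentration,
\begin{equation}\label{eq:delta}
\delta\le D+\sqrt{2x}\quad\text{with probability at least }1-e^{-x}.
\end{equation}
Apply \eqref{eq:subgrad} with $v=0$ and with $v=g$. On $\Omega_0$ we obtain, for all $h$,
\begin{equation}\label{eq:mult}
\begin{aligned}
\Delta(h)&\ge\Delta_+(h)-\delta|h|,\\
2\inr{W,\bX h}&\le2|\xi|\big(\Delta_+(h)+\delta|h|\big)+8N|b|^2+\tfrac12|\bX h|^2 .
\end{aligned}
\end{equation}

\subsection{Deterministic part of the proof}

\begin{Lemma}\label{lem:det}
There is an absolute constant $c_1>0$ such that, on $\Omega_0\cap\{\delta^2\le c_1N\}$, both estimators satisfy
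\[
|\hat t-t^*|^2\le C\Big(|b|^2+\frac{\sigma^2\delta^2}N+\Theta(s)\Big).
\]
\end{Lemma}

\begin{proof}
Let $h=\hat t-s$ and $\Delta=\Delta(h)$. It suffices to bound $|h|^2$.

\emph{The criterion \eqref{eq:sqrt}.} Comparison with $s$ gives $|W-\bX h|\le|W|-10\Delta$. In particular $10\Delta_+\le|W|$, and by squaring,
\[
|\bX h|^2\le2\inr{W,\bX h}-20|W|\Delta+100\Delta^2 .
\]
We have $100\Delta^2\le10|W|\Delta_++100\delta^2|h|^2$ and $|\xi|\le4|W|$. With \eqref{eq:mult}, this gives
\[
\tfrac12|\bX h|^2+2|W|\Delta_+\le8N|b|^2+28|W|\delta|h|+100\delta^2|h|^2 .
\]
Since $\Delta_+^2\le|W|\Delta_+$, Lemma \ref{lem:event}(b) implies
\[
N|h|^2\le C\big(N|b|^2+\tau\sqrt N\delta|h|+\delta^2|h|^2\big).
\]
For small $c_1$ the last term is absorbed by the left-hand side. Hence
\[
|h|^2\le C(|b|^2+\tau^2\delta^2/N)\le C(|b|^2+\sigma^2\delta^2/N).
\]

\emph{The criterion \eqref{eq:rerm}.} Put $\lambda=\sigma\sqrt N$. Comparison with $s$ gives
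\[
|\bX h|^2+10\lambda\Delta+N\Theta(\hat t)\le2\inr{W,\bX h}+N\Theta(s).
\]
By \eqref{eq:mult} and $|\xi|\le2\lambda$,
\begin{equation}\label{eq:basic}
\tfrac12|\bX h|^2+6\lambda\Delta_++N\Theta(\hat t)\le8N|b|^2+14\lambda\delta|h|+N\Theta(s).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
N|h|^2\le C\big(N|b|^2+\lambda\delta|h|+N\Theta(s)\big),
\end{equation}
which proves the lemma.

Suppose $d\le2N$. Since $\sqrt\Theta$ is a seminorm, $\Theta(h)\le2\Theta(\hat t)+2\Theta(s)$. So \eqref{eq:claim} follows from \eqref{eq:basic} and Lemma \ref{lem:event}(d).

Suppose $d>2N$, so that $\Theta=0$. The point $s+w$, with $w$ as in Lemma \ref{lem:event}(c), has zero residual. Hence $\Phi(\hat t)\le\Phi(s+w)$, and
\[
\Delta_+\le\Phi(w)\le C|W|\le C(\lambda+\sqrt N|b|).
\]
It follows that $\Delta_+^2\le C(\lambda\Delta_++N|b|^2)$. Now \eqref{eq:claim} follows from \eqref{eq:basic} and Lemma \ref{lem:event}(b).
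\end{proof}

\subsection{Conclusion of the proof}

Let $1\le k,x\le c_0N$, and take $s$ from Proposition \ref{prop:norm}(ii) with $t=t^*$. Then $|b|\le C\rho\eps_k$ and $D^2\le Ck$. Choosing $u=t^*$ in the definition of $\Theta$ gives $\Theta(s)\le C\rho^2\eps_k^2$. For small $c_0$ we have $D^2\le N/64$, and $\delta^2\le C(k+x)\le c_1N$ on the event in \eqref{eq:delta}. Lemma \ref{lem:det} gives the deviation bound in part 1. For $x=2$ and large $N_0$, its probability is at least $3/4$.

For $k=0$, take $s=0$. Then $\Theta(s)=0$ and $|b|\le\rho\eps_0$, and $\delta=0$ with probability at least $0.9$. So $|\hat t-t^*|^2\le C\rho^2\eps_0^2$ with probability at least $3/4$. Choosing the best $k$ completes part 1.

Part 2 is proved in Section \ref{sec:lower}. For part 3, let $n=\lfloor c_0N/20\rfloor$. Then $r_N^2(\rho,c_0N)\le r_n^2(\rho,20n)$, which gives the first bound. Under \eqref{eq:reg}, every $k\in(c_0N,20N]$ satisfies
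\[
\rho^2\eps_k^2+\frac{\sigma^2k}N\ge\rho^2\eps_{20N}^2+c_0\sigma^2\ge\frac c{A^2}\big(\rho^2\eps_{c_0N}^2+c_0\sigma^2\big)\ge\frac c{A^2}\,r_N^2(\rho,c_0N).
\]
Hence $r_N^2(\rho,c_0N)\le CA^2r_N^2(\rho,20N)$, which gives the second bound. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For the $\ell_1^d$-ball and $1\le k\le cd$, the number $\eps_k$ has order $\min\big(1,\sqrt{\log(ed/k)/k}\big)$. The upper estimate follows from Sch\"utt's entropy bound \cite{Sch}, since $\cN(K,r)\le e^k$ implies $\eps_k\le4r$. The lower estimate follows from the Varshamov--Gilbert packing of the vectors with $j$ entries equal to $1/j$ and the others zero. Thus $\eps_{c_0N}\le C\eps_{20N}$ if $N\le cd$, and $\eps_{c_0N}=0$ if $N\ge Cd$. In between, $\eps_{c_0N}\le C/\sqrt d$. In each of the stated cases, \eqref{eq:reg} holds with an absolute constant $A$.
\end{proof}

\section{Technical material and proof of Proposition \ref{prop:necessary}}\label{sec:tech}

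\subsection{Proof of Theorem \ref{thm:select}}

The cells below are those of semi-discrete optimal transport \cite{AHA}. One-dimensional transport was used to analyse symmetric penalties in \cite{Cel}. We need the following consequence of Talagrand's transportation inequality \cite{Tal}: for every closed set $U$ in a Euclidean space,
\begin{equation}\label{eq:T2}
\E\dist^2(G,U)\le2\log(1/\gamma(U)).
\end{equation}

Add $\log2$ to every weight, and add the space $\R^d$ to the family with weight $\log2$. Since $4\log2<3$, it suffices to prove the bound $B_m:=3\dim E_m+4x_m$ for the new family. Label each $s\in\R^d$ with an index $m(s)$ that minimizes $B_m$ subject to $s\in E_m$.

For a finite set $S\subset\R^d$, $a\in\R^S$ and $s\in S$, define
\[
C_s(a)=\{v:\ a_{s'}\ge a_s+\inr{v,s'-s}\text{ for all }s'\in S\},\qquad F_s(a)=\E\dist^2(G,C_s(a)),
\]
with $F_s(a)=\infty$ if the cell is empty. The constraints are jointly linear in $(a,v)$, so $F_s$ is convex.

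\medskip\noindent\emph{Step 1: a bound on average.} Let $p$ be a probability vector on $S$ with positive entries. We find $a$ such that
\begin{equation}\label{eq:average}
\sum_sp_sF_s(a)\le\sum_sp_sB_{m(s)}.
\end{equation}
Consider the function $a\mapsto\E\max_s(\inr{G,s}-a_s)+\sum_sp_sa_s$. It is unchanged by adding a constant to $a$, and it is at least $\sum_sp_sa_s$ when $\min_sa_s=0$. So it has a minimizer $a$. Ties in the maximum have probability zero, so its partial derivatives are $p_s-\gamma(C_s(a))$. Therefore $\gamma(C_s(a))=p_s$ for every $s$.

Fix a label $m$ with $\pi_m:=\sum_{m(s)=m}p_s>0$. Write $E=E_m$ and $U=\bigcup_{m(s)=m}C_s(a)$, so that $\gamma(U)=\pi_m$. For $z\in E$, let
\[
U_z=\{y\in E^\perp:z+y\in U\},
\]
and let $q(z)$ be the standard Gaussian measure of $U_z$ in $E^\perp$.

The points labelled $m$ lie in $E$, so comparing the values $\inr{z+y,s}-a_s$ among them does not involve $y$. For almost every $z$ there is thus a unique maximizer $s(z)$ among these points, and $z+U_z\subset C_{s(z)}(a)$. By \eqref{eq:T2}, applied in $E^\perp$,
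\[
F_{s(z)}(a)\le\E|P_EG-z|^2+\E\dist^2(P_{E^\perp}G,U_z)\le\dim E+|z|^2+2\log\frac1{q(z)} .
\]
Let $Z$ have the law of $P_EG$ given $G\in U$. It has density $q/\pi_m$ with respect to the Gaussian measure of $E$, and $s(Z)=s$ with probability $p_s/\pi_m$. Since
\[
\E\big[e^{|Z|^2/4}/q(Z)\big]\le2^{\dim E/2}/\pi_m,
\]
Jensen's inequality gives
\[
\E\big[|Z|^2+4\log(1/q(Z))\big]\le2\dim E+4\log(1/\pi_m).
\]
Consequently
\[
\sum_{m(s)=m}p_sF_s(a)\le\pi_m\big(3\dim E_m+4\log(1/\pi_m)\big).
\]
Sum over $m$. Because $\sum_me^{-x_m}\le1$, we have $\sum_m\pi_m\log(1/\pi_m)\le\sum_m\pi_mx_m$, and \eqref{eq:average} follows.

\medskip\noindent\emph{Step 2: a bound at every point of $S$.} Let $\mathcal A$ be the set of $f\in\R^S$ for which some $a$ satisfies $F_s(a)\le f_s$ for all $s$. This set is non-empty, convex, contained in $\R_+^S$, and stable under increasing coordinates. Suppose that $(B_{m(s)})_s$ is not in its closure. Then some non-negative vector $p$ satisfies
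\[
\inf_{f\in\mathcal A}\sum_sp_sf_s>\sum_sp_sB_{m(s)}.
\]
This strict inequality survives a small increase of all the $p_s$, and after normalization it contradicts \eqref{eq:average}. So for every $\eta>0$, some $a$ satisfies $F_s(a)\le B_{m(s)}+\eta$ for all $s\in S$.

\medskip\noindent\emph{Step 3: passage to the limit.} Take increasing finite sets $S_n\ni0$ whose union meets every $E_m$, including $\R^d$, in a dense subset. Let $a^n$ be given by Step 2 for $S_n$ and $\eta=1/n$, normalized so that $a^n_0=0$. By Jensen's inequality, each $C_s(a^n)$ contains a vector $v_s^n$ with $|v_s^n|^2\le3d+3+1/n$. The functions
\[
\phi_n(t)=\max_{s\in S_n}\big(a_s^n+\inr{v_s^n,t-s}\big)
\]
are convex and uniformly Lipschitz, and $\phi_n(s)=a_s^n$ on $S_n$. Pass to a subsequence that converges locally uniformly. Its limit $\phi$ is convex and $\sqrt{3d+3}$-Lipschitz.

Let $s\in E_m$, and choose $s_n\in S_n\cap E_m$ tending to $s$. Let $v$ be a limit point of vectors $v_n\in C_{s_n}(a^n)$. Then $\phi(s')\ge\phi(s)+\inr{v,s'-s}$ for all $s'$ in a dense set, so $v\in\partial\phi(s)$. Hence, for every $y\in\R^d$,
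\[
\dist(y,\partial\phi(s))\le\liminf_n\dist(y,C_{s_n}(a^n)).
\]
Fatou's lemma gives $\E\dist^2(G,\partial\phi(s))\le B_m$.

The functions $t\mapsto\phi(nt)/n$ have subdifferential $\partial\phi(ns)$ at $s$, so they satisfy the same bounds. They converge locally uniformly to a sublinear function $\phi_\infty$, which inherits the bounds by the same limiting argument. Finally, let $\Phi(t)=(\phi_\infty(t)+\phi_\infty(-t))/2$. This is a seminorm, and
\[
\dist^2(y,\partial\Phi(s))\le\tfrac12\dist^2(y,\partial\phi_\infty(s))+\tfrac12\dist^2(-y,\partial\phi_\infty(-s)).
\]
Taking $y=G$ and expectations completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:structure}}

We use two classical results, both in \cite{Pis}. Sudakov's inequality states that $\log\cN(T,r)\le C\ell^*(T)^2/r^2$. Pisier's theorem on regular $M$-ellipsoids \cite[Chapter 7]{Pis} implies that every symmetric convex body $P$ of dimension $n$ has a centered ellipsoid $\cE$ with the following property. For all $t\ge1$, $P$ is covered by $e^{Cn/t}$ translates of $t\cE$, and $\cE$ is covered by $e^{Cn/t}$ translates of $tP$.

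We also use an elementary fact. If $T$ and $V$ are symmetric convex sets, then
\begin{equation}\label{eq:recenter}
T\subset\Lambda+V\ \Longrightarrow\ T\subset\Lambda'+2(T\cap V)\ \text{ for some }\Lambda'\text{ with }\#\Lambda'\le\#\Lambda .
\end{equation}
To see this, choose one point in each non-empty set $T\cap(\lambda+V)$.

The next lemma gains a power of the radius by removing a subspace. Its proof combines Maurey's empirical method with Ornstein--Uhlenbeck smoothing, a device familiar from $K$-convexity \cite{Pis}. Related questions on the entropy of convex hulls are studied in \cite{MS}.

\begin{Lemma}\label{lem:flat}
Let $R,h\ge1$. Let $Q\subset RB$ be a symmetric convex set with a $1$-net $S\subset Q$ such that $\log\#S\le h$. There is a subspace $F$ with $\dim F\le Ch$ such that, for every $r\ge1$, $Q\subset\Lambda+F+3rB$ for some $\Lambda$ with $\log\#\Lambda\le ChR^{3/2}/r^2$.
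\end{Lemma}

\begin{proof}
After doubling $h$, we may assume $S=-S$. Let $\theta$ be any $S$-valued random vector coupled with $G$, and let $M=\E\,\theta G^\top$. We first show that
\begin{equation}\label{eq:trace}
\Tr M\le C_1\sqrt h\,\norm{M}_{HS}+CR^{3/4}\sqrt h
\end{equation}
for an absolute constant $C_1$. Multiplying $(\theta,G)$ by an independent sign does not change $M$, so we may assume $\E\theta=0$.

Put $n=\lceil R\rceil$ and $\alpha=R^{-1/4}$. Let $G_0,G_1',\dots,G_n'$ be independent standard Gaussian vectors, and let $G_i=\alpha G_0+\sqrt{1-\alpha^2}\,G_i'$. Given these vectors, draw $\theta_1,\dots,\theta_n$ independently, $\theta_i$ from the law of $\theta$ given $G=G_i$. The average $\bar\theta$ of the $\theta_i$ lies in $Q$, and $\E\inr{\bar\theta,G_0}=\alpha\Tr M$.

The function $y\mapsto\E[\theta\mid G=y]$ has mean zero and $L_2$ norm at most $R$, and its first Hermite component is $y\mapsto My$. Passing to $\E[\theta_i\mid G_0]$ multiplies the component of degree $j$ by $\alpha^j$. The $\theta_i$ are i.i.d.\ given $G_0$, so
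\[
\E|\bar\theta|^2\le\alpha^2\norm{M}_{HS}^2+\alpha^4R^2+R^2/n\le\alpha^2\norm{M}_{HS}^2+2R .
\]
Let $\tilde\theta$ be a point of $S$ nearest to $\bar\theta$, with ties broken by a fixed rule. The vector $\bar\theta-\tilde\theta$ takes at most $e^{nh}$ values, all in $B$. Hence $\E\inr{\bar\theta-\tilde\theta,G_0}\le\sqrt{2nh}$. By the Cauchy--Schwarz inequality,
\[
\E\inr{\tilde\theta,G_0}\le(\E|\tilde\theta|^2)^{1/2}\Big(\E\max_{s\in S\setminus\{0\}}\frac{\inr{G_0,s}^2}{|s|^2}\Big)^{1/2}\le C\sqrt h\,\big(\alpha\norm{M}_{HS}+\sqrt{2R}+1\big).
\]
Adding the two bounds and dividing by $\alpha$ proves \eqref{eq:trace}.

The matrices $M$ arising from all couplings form a bounded convex set, and $\sup_M\Tr((I-A)M)=\ell^*((I-A)S)$ for every matrix $A$. By the minimax theorem and \eqref{eq:trace}, some $A$ with $\norm{A}_{HS}\le C_1\sqrt h$ satisfies
\[
\ell^*((I-A)S)\le CR^{3/4}\sqrt h .
\]
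Split the singular value decomposition as $A=A_1+A_2$, where $A_2$ has operator norm at most $1/2$ and $A_1$ has rank at most $4C_1^2h$. Let $F$ be the range of $(I-A_2)^{-1}A_1$. The identity
\[
x-(I-A_2)^{-1}A_1x=(I-A_2)^{-1}(I-A)x
\]
gives $\dist(x,F)\le2|(I-A)x|$ for all $x$.

By Sudakov's inequality, $S$ splits into at most $\exp(ChR^{3/2}/r^2)$ classes, in each of which $|(I-A)(s-s')|\le r$. Let $\Lambda$ contain one point of each class. Then $S\subset\Lambda+F+2rB$, and $Q\subset S+B$ completes the proof.
\end{proof}

We now iterate. Rescale $K$ so that $\eps_k=1/2$, and put $\beta=1/50$. Say that $K$ has \emph{type} $(u,\eta)$ if
\[
K\subset\Lambda+E+uB\quad\text{with}\quad\dim E\le ku^\beta\quad\text{and}\quad\log\#\Lambda\le\eta .
\]

\begin{Lemma}\label{lem:step}
There is an absolute constant $u_0\ge4$ such that, for $u\ge u_0$, type $(u,\eta)$ implies type $(u^{9/10},\eta+Cku^{-\beta})$.
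\end{Lemma}

\begin{proof}
\emph{Reducing the dimension to $Ck$.} Let $K_1=K\cap(E+uB)$. By \eqref{eq:recenter}, $K$ is covered by $e^\eta$ translates of $2K_1$. Let $P=P_EK_1$, let $\cE\subset E$ be its Pisier ellipsoid, and put $t=u^\beta$. Let $E_1$ be the span of the semi-axes of $\cE$ of length at least $tu$. If $E=\{0\}$, take $P=\cE=E_1=\{0\}$.

The ball $T=uB\cap E_1$ is contained in $\cE/t$, so it is covered by $e^{Ck}$ translates of $P$. By \eqref{eq:recenter}, it is covered by $e^{Ck}$ translates of $2(P\cap uB)$. Also $P\cap uB\subset P_E(K\cap2uB)$. Volume comparison and \eqref{eq:cover} give
\[
2^{\dim E_1}\le\cN(T,u/2)\le e^{Ck}\,\cN(K\cap2uB,u/4)\le e^{Ck}.
\]
So $\dim E_1\le Ck$.

Next, $P$ is covered by $e^{Ck/t}$ translates of $t^2\cE$. We have $t^2\cE\subset E_1+t^3uB$ and $K_1\subset P+uB$. Put
\[
R=2u^{1+3\beta},\qquad K_2=K\cap(E_1+RB).
\]
Using \eqref{eq:recenter} once more,
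\begin{equation}\label{eq:K2}
K\text{ is covered by }\exp(\eta+Cku^{-\beta})\text{ translates of }4K_2 .
\end{equation}

\emph{Reducing the radius.} Let $Q=P_{E_1^\perp}K_2$, so that $Q\subset RB$. We first bound the entropy of $Q$. The body $P_{E_1}K_2$ is covered by $(3R)^{\dim E_1}$ translates of $R^{-1}P_{E_1}K_2$, and this partitions $K_2$ into classes.

If $x$ and $x'$ are in the same class, then $P_{E_1}(x-x')=P_{E_1}y$ for some $y\in(2/R)K_2$. The vector $z=x-x'-y$ lies in $4K_2\cap E_1^\perp$, which is contained in $4(K\cap RB)$. Moreover
\[
|P_{E_1^\perp}(x-x')-z|=|P_{E_1^\perp}y|\le2 .
\]
Therefore, by \eqref{eq:cover},
\[
\cN(Q,6)\le(3R)^{\dim E_1}\,\cN(K\cap RB,1)\le\exp(Ck\log u).
\]

Apply Lemma \ref{lem:flat} to $Q/12$, with $h=Ck\log u$ and $r=u^{9/10}/144$. Since $K_2\subset Q+E_1$, we obtain
\[
4K_2\subset\Lambda'+(E_1+F)+u^{9/10}B .
\]
For $u\ge u_0$ with $u_0$ large enough,
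\[
\log\#\Lambda'\le Ck(\log u)\,u^{1.59-1.8}\le Cku^{-\beta},\qquad\dim(E_1+F)\le Ck\log u\le k(u^{9/10})^\beta .
\]
Together with \eqref{eq:K2}, this proves the lemma.
\end{proof}

Since $K$ is bounded, it has type $(u,0)$ for some $u\ge u_0$. Apply Lemma \ref{lem:step} until $u$ falls below $u_0$. Read backwards, the values of $u$ at which the lemma was applied are at least $u_0^{(10/9)^j}$, $j=0,1,\dots$. The accumulated entropy is thus at most
\[
Ck\sum_{j\ge0}u_0^{-\beta(10/9)^j}\le Ck .
\]
The final subspace has dimension at most $ku_0^\beta$, and the final radius is at most $u_0=2u_0\eps_k$. This proves Theorem \ref{thm:structure}. \qed

\subsection{The minimax lower bound}\label{sec:lower}

We prove part 2 of Theorem \ref{thm:main}, writing $N$ for $n$. The case $\rho=0$ is trivial. Replacing $K$ by $\rho K$, we assume $\rho=1$ and write $\cR=\cR_N(1)$.

\medskip\noindent\emph{The effect of the noise.} This part is classical \cite{YB,Ney23}. We show that
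\begin{equation}\label{eq:fano}
\cR\ge c\min\big(\eps_k^2,\ \sigma^2(k+1)/N\big)\qquad\text{for all }k\ge0 .
\end{equation}
The Kullback--Leibler divergence between the laws of the sample under $t$ and $t'$ is $N|t-t'|^2/(2\sigma^2)$. For $k\le2$, test between two points $\pm t\in K$ with $|t|=\min(\eps_0,\sigma/\sqrt N)/4$. The total variation distance is at most $1/4$, and \eqref{eq:fano} follows.

For $k\ge3$, let $\eps<\eps_k$ satisfy $\eps^2\le\sigma^2k/(2N)$. Put the uniform prior on more than $e^k$ points of $K\cap\eps B$ at mutual distances at least $\eps/2$. The mutual information with the sample is at most $k/4$. By Fano's inequality every test errs with probability at least $1/2$, so $\cR\ge\eps^2/16$.

\medskip\noindent\emph{The effect of the design.} We show that, however small $\sigma$ is,
\begin{equation}\label{eq:noiseless}
\cR\ge c\,\eps_{20N}^2 .
\end{equation}
The argument adapts the energy method of Kaufman \cite{Kau} for projections of fractal measures.

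Let $k=20N$ and $\eps<\eps_k$. Let $T\subset K\cap\eps B$ be an $\eps/2$-separated set with more than $e^k$ points. Draw $\theta_1,\theta_2,\dots$ independently and uniformly from $T$, and put
\[
t^*=\sum_{j\ge1}9^{-j}\theta_j\in K .
\]
If two sequences first differ at index $j$, their sums are at distance at least $9^{-j}(\eps/2-2\eps/8)=9^{-j}\eps/4$. In particular, an estimator with error less than $\eps/72$ identifies $\theta_1$.

We bound the mutual information $I=I(\theta_1;\bX,Y)$. Lowering $\sigma$ can only increase $I$, so we assume $\sigma\le\eps$. With $H$ denoting differential entropy,
\[
I=H(Y\mid\bX)-H(\bX\omega+\xi\mid\bX),\qquad\omega=\sum_{j\ge2}9^{-j}\theta_j .
\]
Each $Y_i$ has variance at most $2\eps^2$, so the first term is at most $\frac N2\log(4\pi e\eps^2)$.

Let $f_\bX$ be the density of $\bX\omega+\xi$ given $\bX$. By Jensen's inequality, $H(\bX\omega+\xi\mid\bX)\ge-\log\E\int f_\bX^2$. Let $\omega'$ be an independent copy of $\omega$. The two sequences first differ at index $j\ge2$ with probability at most $e^{-k(j-2)}$. Hence
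\[
\E\int f_\bX^2=\E\big[2\pi(|\omega-\omega'|^2+2\sigma^2)\big]^{-N/2}\le\sum_{j\ge2}e^{-k(j-2)}\Big(\frac{4\cdot9^j}\eps\Big)^N\le2\Big(\frac{324}\eps\Big)^N .
\]
It follows that $I\le8N+\log2$. By Fano's inequality, every guess of $\theta_1$ is wrong with probability at least $1-(8N+2\log2)/(20N)>1/2$. This proves \eqref{eq:noiseless}.

\medskip\noindent\emph{Combining the two bounds.} Let $k$ be the first index with $\eps_k^2<\sigma^2(k+1)/N$. Then
\begin{equation}\label{eq:cross}
\eps_k^2+\sigma^2k/N\le C\cR .
\end{equation}
For $k=0$, this is \eqref{eq:fano}. For $k\ge1$, the left-hand side is at most $3\sigma^2k/N$, and \eqref{eq:fano} at $k-1$ gives $\cR\ge c\sigma^2k/N$.

If $k\le20N$, then \eqref{eq:cross} is the required bound. Otherwise $\eps_{20N}^2\ge20\sigma^2$, so $r_N^2(1,20N)\le2\eps_{20N}^2$, and \eqref{eq:noiseless} applies. \qed

\subsection{Proof of Proposition \ref{prop:necessary}}

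The example is in the spirit of the counterexamples for least squares in \cite{Zhang,Cha}. Write $t=(t_1,t')\in\R\times\R^{d-1}$, and set
\[
a=4d^{-1/4},\qquad\norm{t}=|t_1|+|t'|/a,\qquad\sigma=a\sqrt N,\qquad t^*=e_1 .
\]
If $\eps\ge8a$, the first coordinates of an $\eps/2$-separated subset of $K\cap\eps B$ are $\eps/4$-separated, so the subset has at most $9$ points. Hence $\eps_3\le8a$, and Theorem \ref{thm:main} gives a squared error of at most $Ca^2\le C/\sqrt d$.

Let $\eta=\bX^\top\xi/N$. For large $d$, with probability at least $3/4$, the matrix $\bX^\top\bX/N$ has operator norm at most $9$, $|\eta_1|\le1$, and $|\eta'|\ge a\sqrt d/2$. Work on this event, and suppose that $|t-t^*|\le1/2$. The vector $z=\bX^\top(Y-\bX t)/N$ satisfies $|z-\eta|\le9/2$. So, for large $d$,
\[
|z_1|\le6,\qquad a|z'|\ge8-9a/2\ge7 .
\]
For small $\nu>0$, add $\nu az'/|z'|$ to $t'$. Since $t_1\ge1/2$, a change of at most $\nu$ in $t_1$ restores the value of $\norm{t}$. The empirical risk changes by at most $-14\nu+12\nu+O(\nu^2)$, which is negative. Thus $t$ is not a minimizer for any penalty of the form $\psi(\norm{t})$. \qed

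\section{Minimax regularization in the fixed design setup}\label{sec:fixed}

Now let $\bX\ne0$ be deterministic, and measure the error by $N^{-1}|\bX(\hat t-t^*)|^2$. Define the minimax rate $\cR_\bX(\rho)$ as in Definition \ref{def}, with this loss. In \cite[Section 4]{DL}, optimality is addressed for the $\ell_1^d$ norm, under the restricted isometry property and outside a ball around the origin. None of these restrictions is needed below.

The set $\bX K$ is a symmetric convex body in the range $V$ of $\bX$. Let $\Phi_\bX$ be the norm on $V$ that Proposition \ref{prop:norm} associates with it.

\begin{Theorem}\label{thm:fixed}
For every norm, every design and every $\sigma>0$, the convex function $\Psi(t)=(2\sigma/N)\,\Phi_\bX(\bX t)$ is a minimax regularization function over $\R^d$. More precisely, for every $t^*$, with $\rho=\norm{t^*}$ and with probability at least $3/4$,
\[
\frac1N|\bX(\hat t-t^*)|^2\le\frac CN\min_{k\ge0}\big(\rho^2\eps_k(\bX K)^2+\sigma^2k\big)\le C'\cR_\bX(\rho),
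\]
where $C$ and $C'$ are absolute constants.
\end{Theorem}

\begin{proof}
Let $\mu^*=\bX t^*$, so that $P_VY=\mu^*+\sigma G$ with $G$ standard Gaussian in $V$. The vector $\hat\mu=\bX\hat t$ is the image of $P_VY$ under the proximal map of $\sigma\Phi_\bX$. This map is $1$-Lipschitz, and it sends $s+\sigma v$ to $s$ whenever $v\in\partial\Phi_\bX(s)$. Hence, as in \cite{OH}, for every $s\in V$,
\[
|\hat\mu-\mu^*|\le2|\mu^*-s|+\sigma\dist(G,\partial\Phi_\bX(s)).
\]
Recall that $\mu^*\in\rho\,\bX K$. If the minimum in the statement is attained at some $k\ge1$, use Proposition \ref{prop:norm}(ii) and Markov's inequality. If it is attained at $k=0$, take $s=0$ and use Proposition \ref{prop:norm}(i). This proves the first inequality.

The second inequality is the known local entropy lower bound \cite{Ney23}. In our notation, the divergence between the laws with means $\mu$ and $\mu'$ is $|\mu-\mu'|^2/(2\sigma^2)$. So the proofs of \eqref{eq:fano} and \eqref{eq:cross} apply to the body $\rho\,\bX K$, with $1$ in place of $N$. Dividing by $N$ gives the result.
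\end{proof}

\end{document}
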